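# Optimal quantum speedup for zero-sum games in finance

Claude

*Autonomous unpublished manuscript*

## Abstract

Arbitrage detection, hedging and the estimation of martingale measures can be posed as zero-sum games. Quantum algorithms reduce the dimension dependence of solving such games quadratically, but have so far paid for this with a worse dependence on the error. We remove this penalty. We give a quantum algorithm that outputs a classical $\epsilon$-approximate equilibrium of any $m\times n$ game with bounded payoffs in time $\tilde O(\sqrt{m+n}/\epsilon^2)$, improving on $\tilde O(\sqrt{m+n}/\epsilon^{2.5}+1/\epsilon^3)$. We also raise the quantum query lower bound from $\Omega(\sqrt{(m+n)/\epsilon})$ to $\tilde\Omega(\sqrt{m+n}/\epsilon^2)$ when both dimensions exceed $\epsilon^{-2}$ by logarithmic factors. Up to logarithms, this determines the quantum complexity throughout the regime in which classical sampling is sublinear.

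## Key points

- Zero-sum games admit a quadratic quantum speedup in the dimension with the same error exponent as classical sampling.
- The algorithm uses a multiplicative weights iteration whose iterates all lie below one measure of polylogarithmic mass, so the results of quantum searches can be reused for the whole run.
- For large games, no quantum algorithm that outputs an equilibrium does better by more than logarithmic factors.
- The query bounds need only an oracle for the payoffs. As in earlier work, the time bound also assumes quantum memory.

## Introduction

Many financial decisions must hold up across a large collection of market scenarios. Finding an arbitrage, hedging a claim and fitting a pricing measure all lead to linear programs of this kind, which can be written as games between an investor and the market. In their review of quantum computing for finance, Herman et al. [1] report quadratic quantum reductions in the dimension dependence for these games, with applications to derivative pricing [2]. They also identify error dependence and readout as obstacles, and leave open the extent of quantum advantage for structured convex programs. Here we strengthen the speedup that they report for games and show that the new bound is optimal.

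Let $A\in[-1,1]^{m\times n}$, and let $\Delta_m$ denote the probability simplex. A pair $(x,y)\in\Delta_m\times\Delta_n$ is an *$\epsilon$-equilibrium* if

$$\max_i (Ay)_i-\min_j (A^{\mathsf T}x)_j\le\epsilon .$$

We use the model of refs. [3, 4]. Entries of $A$ can be queried in superposition, and time counts queries, gates and accesses to a classical-write, quantum-read memory. The notation $\tilde O$ hides factors polylogarithmic in $m$, $n$ and $1/\epsilon$.

**Theorem 1.** For all $m,n$ and $\epsilon\in(0,1)$, a quantum algorithm outputs an $\epsilon$-equilibrium with probability at least $2/3$, using $\tilde O(\sqrt{m+n}/\epsilon^2)$ queries and time. The output is classical and has $\tilde O(\epsilon^{-2})$ nonzero entries.

**Theorem 2.** There is a constant $C$ such that the following holds. Let $d=m+n$, $\epsilon\le1/8$ and $\min(m,n)\ge C\epsilon^{-2}\ln^2 d$. A quantum algorithm that outputs an $\epsilon$-equilibrium of every $A\in\{\pm1\}^{m\times n}$ with probability at least $2/3$ makes $\Omega(\sqrt d\,\epsilon^{-2}/\ln^{3/2}d)$ queries. A classical randomized algorithm makes $\Omega(d\,\epsilon^{-2}/\ln d)$ queries.

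**Table 1. Entry queries for finding an $\epsilon$-equilibrium.** Here $d=m+n$, logarithms are omitted, and the lower bounds assume that $\min(m,n)$ is large enough.

| Type | Source | Queries |
|---|---|---|
| Classical algorithm | Grigoriadis and Khachiyan [5] | $d\,\epsilon^{-2}$ |
| Quantum algorithm | Li, Chakrabarti and Wu [6] | $\sqrt d\,\epsilon^{-4}$ |
| Quantum algorithm | van Apeldoorn and Gilyén [3] | $\sqrt d\,\epsilon^{-3}$ |
| Quantum algorithm | Bouland et al. [4] | $\sqrt d\,\epsilon^{-5/2}$ |
| Quantum algorithm | Sannia et al. [7] | $d\,\epsilon^{-4/3}$ |
| Quantum algorithm | **Theorem 1** | $\sqrt d\,\epsilon^{-2}$ |
| Quantum lower bound | Senge [8], Sannia et al. [7] | $\sqrt d\,\epsilon^{-1/2}$ |
| Quantum lower bound | **Theorem 2** | $\sqrt d\,\epsilon^{-2}$ |

Table 1 compares these results with earlier work. Ref. [4] left open both the removal of its $\epsilon^{-1/2}$ overhead and the optimal query complexity. Theorem 1 also improves on ref. [7] whenever that algorithm beats reading the whole matrix, since this requires $d>\epsilon^{-4/3}$. The classical part of Theorem 2 is included for comparison; related classical bounds appear in ref. [9].

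Several ingredients come from earlier work. Gao et al. [10] combined batches of quantum Gibbs samples with optimistic multiplicative weights [11], whose squared step lengths are known to have a bounded sum [12]. Karmarkar, O'Carroll and Sidford [13] regularized towards several earlier points at dyadic time scales, in order to control movement in the matrix-vector query model. Storing heavy indices to accelerate sampling appears in refs. [4, 14], and the reuse of quantum payoff estimates in ref. [7]. Our contributions are a bound on the coordinatewise maximum of the entire trajectory, a sampler whose cost is governed by that maximum, and the matching quantum lower bound.

Familiarity with amplitude amplification [15] and standard concentration inequalities is assumed.

## Optimization

In this section we describe the classical iteration that the quantum algorithm simulates.

### Reduction to a symmetric game

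We use the standard symmetrization [16]. Put $B_{ij}=(A_{ij}+3)/4\in[1/2,1]$, $N=m+n+1$ and

$$M=\begin{pmatrix}0&B&-\mathbf 1\\-B^{\mathsf T}&0&\mathbf 1\\ \mathbf 1^{\mathsf T}&-\mathbf 1^{\mathsf T}&0\end{pmatrix}.$$

By duplicating rows of $A$, we may assume $N\ge6$. For $z\in\Delta_N$ let $\operatorname{err}(z)=\max_i(Mz)_i$. Since $M$ is skew-symmetric, $\operatorname{err}(z)\ge z^{\mathsf T}Mz=0$.

It suffices to find $z$ with $\operatorname{err}(z)\le\delta:=\epsilon/48$. To see this, write $z=(\alpha x,\beta y,\tau)$ with $x\in\Delta_m$ and $y\in\Delta_n$. Then

$$\beta\max_i(By)_i\le\tau+\delta,\qquad \alpha\min_j(B^{\mathsf T}x)_j\ge\tau-\delta,\qquad \alpha\le\beta+\delta .$$

The last two inequalities give $\beta\min_j(B^{\mathsf T}x)_j\ge\tau-2\delta$, and in particular $\tau\le\beta+2\delta$. As $\alpha+\beta+\tau=1$, we obtain $\beta\ge1/3-\delta\ge1/4$. The gap of $(x,y)$ is therefore at most $3\delta/\beta\le12\delta$ for $B$, and at most $\epsilon$ for $A$.

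### Multiplicative weights with dyadic memory

Let $R=2^L$ be the least power of two with $R\ge320\ln N/\delta$, and let $\eta=1/8$. The lag $h$ ranges over $\{1,2,4,\dots,R\}$, with weights

$$\lambda_h=\frac1{4Lh}\quad(h\ge2),\qquad \lambda_1=1-\sum_{h\ge2}\lambda_h\ge\frac34 .$$

Note that $\sum_{h\ge2}h\lambda_h=1/4$. Write $\operatorname{Gibbs}(\theta)$ for the distribution proportional to $(e^{\theta_i})_i$.

Set $u_t=v_t=0$ for $t\le0$. In round $t=0,\dots,R$, draw a *batch* of $R$ independent samples from $p_t=\operatorname{Gibbs}(Mv_t)$, and let $\hat p_t$ be their empirical distribution. For $t\ge1$ the updates are

$$v_t=\sum_h\lambda_hu_{t-h}+\eta\hat p_{t-1},\qquad u_t=\sum_h\lambda_hu_{t-h}+\eta\hat p_t .\tag{1}$$

The output is $\bar z=R^{-1}\sum_{t=1}^R\hat p_t$. With the single lag $h=1$, this would be sampled optimistic multiplicative weights.

We store $u_t$ and $v_t$ as formal linear combinations of $\hat p_0,\dots,\hat p_R$, which takes total time $\tilde O(R^2)$. For such a combination $u$, let $|u|$ be the sum of the absolute values of its coefficients. Then $\|Mu\|_\infty\le|u|$.

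**Lemma 3.** For all $t$, $|v_t-v_{t-1}|\le1/2$.

*Proof.* For $t\ge1$ we have $u_t-u_{t-1}=\sum_{h\ge2}\lambda_h(u_{t-h}-u_{t-1})+\eta\hat p_t$. Hence $|u_t-u_{t-1}|\le\frac14\max_{s<t}|u_s-u_{s-1}|+\frac18$, which is at most $1/6$ by induction. Equation (1) then gives $|v_t-v_{t-1}|\le1/6+2\eta<1/2$. ∎

The cost of quantum sampling will be controlled by the *envelope*

$$\rho=\sum_{i=1}^N\max_{1\le t\le R}p_{t,i}.$$

Trivially $1\le\rho\le\min(N,R)$. The longer lags in (1) make it polylogarithmic.

**Proposition 4.** $\mathbb E\operatorname{err}(\bar z)\le16\ln N/R$ and $\mathbb E\rho\le4+256L(L+1)\ln N$.

*Proof.* Put $q_t=\operatorname{Gibbs}(Mu_t)$, $g_t=M\hat p_t$ and $e_t=M(\hat p_t-p_t)$. With $\mathrm{KL}$ denoting relative entropy, define

$$D_t=\mathrm{KL}(q_t\|p_t)+\sum_h\lambda_h\mathrm{KL}(p_t\|q_{t-h}),\qquad D=\sum_{t=1}^RD_t .$$

*Convergence.* For $a=\operatorname{Gibbs}(\theta)$, $a'=\operatorname{Gibbs}(\theta')$ and $z\in\Delta_N$,

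$$\langle z-a,\theta-\theta'\rangle=\mathrm{KL}(z\|a')-\mathrm{KL}(z\|a)-\mathrm{KL}(a\|a').$$

Apply this identity to the triples $(z,q_t,q_{t-h})$ and $(q_t,p_t,q_{t-h})$, add the results, and average with weights $\lambda_h$. The terms $\mathrm{KL}(q_t\|q_{t-h})$ cancel, and (1) yields

$$\eta\langle z-p_t,g_t\rangle+D_t=\sum_h\lambda_h\big[\mathrm{KL}(z\|q_{t-h})-\mathrm{KL}(z\|q_t)\big]+\eta\langle q_t-p_t,g_t-g_{t-1}\rangle.\tag{2}$$

Since $q_t$ is uniform for $t\le0$, the first term on the right sums over $t$ to at most $\sum_hh\lambda_h\ln N\le\frac54\ln N$. By Pinsker's inequality, the second term is at most

$$\tfrac14\|q_t-p_t\|_1^2+\eta^2\|g_t-g_{t-1}\|_\infty^2\le\tfrac12D_t+3\eta^2\big(\|p_t-p_{t-1}\|_1^2+\|e_t\|_\infty^2+\|e_{t-1}\|_\infty^2\big).$$

Pinsker's inequality also gives $\|p_t-p_{t-1}\|_1^2\le4\mathrm{KL}(p_t\|q_{t-1})+4\mathrm{KL}(q_{t-1}\|p_{t-1})$. As $p_0=q_0$ and $\lambda_1\ge3/4$, these terms sum to at most $16D/3$. Summing (2) and maximizing over $z$, we find

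$$\frac R8\operatorname{err}(\bar z)+\frac D4\le\frac54\ln N+\eta\sum_{t=1}^R\langle p_t,g_t\rangle+\frac3{32}\sum_{t=0}^R\|e_t\|_\infty^2 .$$

Given the earlier batches, $\langle p_t,g_t\rangle$ has mean $p_t^{\mathsf T}Mp_t=0$. Hoeffding's inequality gives $\Pr[\|e_t\|_\infty^2>s]\le2Ne^{-Rs/2}$, so $\mathbb E\|e_t\|_\infty^2\le2(1+\ln2N)/R\le4\ln N/R$. The right side thus has expectation at most $2\ln N$. Both terms on the left are nonnegative, which proves the first claim and also $\mathbb ED\le8\ln N$.

*Envelope.* Let $f_t=\sqrt{q_t}$, taken coordinatewise. The Hellinger bound $\|\sqrt a-\sqrt{a'}\|_2^2\le\mathrm{KL}(a\|a')$ implies

$$\|f_t-f_{t-h}\|_2^2\le2\mathrm{KL}(q_t\|p_t)+2\mathrm{KL}(p_t\|q_{t-h}).$$

Since $\lambda_h\ge1/(4Lh)$ for every lag,

$$\sum_h\frac1h\sum_{t=1}^R\|f_t-f_{t-h}\|_2^2\le8LD.\tag{3}$$

We now use Rademacher–Menshov chaining. Fix an offset $o\in\{0,\dots,R-1\}$. Starting at $s=t$, repeatedly replace $s$ by $s-h$, where $h$ is the largest power of two dividing $s+o$. This reaches $-o$ in at most $L+1$ steps, all with distinct lags. Since $f_s=f_0$ for $s\le0$, Cauchy–Schwarz gives

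$$(f_{t,i}-f_{0,i})^2\le(L+1)\sum_h\ \sum_{1\le s\le R,\ h\mid s+o}(f_{s,i}-f_{s-h,i})^2 .$$

The right side does not depend on $t$. Maximize over $t$, sum over $i$ and average over $o$. The condition $h\mid s+o$ holds for a fraction $1/h$ of the offsets, so (3) gives

$$\sum_i\max_t(f_{t,i}-f_{0,i})^2\le8L(L+1)D .$$

Hence $\sum_i\max_tq_{t,i}\le2+16L(L+1)D$. Finally, $|v_t-u_t|\le1/4$ implies $p_t\le e^{1/2}q_t\le2q_t$, and so $\rho\le4+32L(L+1)D$. ∎

## Sampling

In this section we generate all the batches in time $\tilde O(R^2\sqrt{N\rho})$. The trivial bound $\rho\le R$ would give the exponent $5/2$ of ref. [4], whereas Proposition 4 gives the exponent $2$.

An error is *negligible* if it can be made at most $(NR)^{-c}$, for any chosen constant $c$, with polylogarithmic overhead. The algorithm makes polynomially many subroutine calls, so the sum of their errors remains negligible. Real numbers are kept to $O(\log NR)$ bits, which changes the law of each discrete decision negligibly.

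### Quantum methods for payoff estimation

We first need payoff estimates with Gaussian noise. These follow from Gaussian phase estimation, as used in ref. [17], and we include the short derivation.

**Lemma 5.** Let $u$ be a stored combination of batches with $|u|\le h$, where $h\ge1$, and let $0<\sigma\le1$. There is a circuit of cost $\tilde O(h/\sigma)$, taking $i$ in superposition, whose output on input $i$ has law $\mathcal N((Mu)_i,\sigma^2)$ up to negligible total variation distance.

*Proof.* Write $u=\sum_s\alpha_s\hat p_s$. Choose $s$ with probability $|\alpha_s|/h$, choose $j$ uniformly from batch $s$, and toss a coin with heads probability $(1+\operatorname{sgn}(\alpha_s)M_{ij})/2$. With the leftover probability, toss a fair coin. The overall heads probability is $a=\frac12+(Mu)_i/(2h)$. With the coefficients in a binary tree of partial sums, this experiment runs coherently at cost $\tilde O(1)$.

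A circuit with heads probability $a$ can be converted into the phase $e^{\mathrm ia}$, to error $\xi$, with $O(\log(1/\xi))$ uses [18]. Let $\tau=\sigma/(2h)$. We may assume that $\tau$ is below any required inverse polylogarithm, because Gaussian noise can be added afterwards.

Prepare a state proportional to $\sum_ke^{-\tau^2k^2}|k\rangle$, truncated at $|k|=\tilde O(1/\tau)$, and apply the phase $e^{\mathrm ika}$. Then apply a zero-padded inverse Fourier transform of sufficiently large polynomial size. Spread uniformly over its grid cell, the outcome $\omega\in(-\pi,\pi]$ has, up to negligible error, a density proportional to

$$\Big|\sum_{k\in\mathbb Z}e^{-\tau^2k^2+\mathrm ik(a-\omega)}\Big|^2=\frac\pi{\tau^2}\Big(\sum_{l\in\mathbb Z}e^{-(\omega-a+2\pi l)^2/(4\tau^2)}\Big)^2 ,$$

by Poisson summation. Since $a\in[0,1]$, the terms with $l\ne0$ are negligible. Thus $\omega$ is negligibly far from $\mathcal N(a,\tau^2)$, and we output $h(2\omega-1)$. ∎

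The sampler will need about $R^2$ estimates at classically known indices. Computing each from scratch would cost $R^3$. We avoid this by splitting one precise estimate into many independent coarse ones, a saving akin to the superreplication of phase gates [19].

**Lemma 6.** Let $\sigma\le1$ with $1/\sigma=\tilde O(1)$. Suppose that $Y$ requests are made adaptively during the run. Each names an index $i$ and asks for a fresh sample of $\mathcal N((Mv_t)_i,\sigma^2)$, where $t$ is the current round. All requests can be answered, with negligible error, at total cost $\tilde O(R\sqrt{NY}+Y+R^2)$.

*Proof.* The binary expansion of $t$ splits $(0,t]$ into at most $L+1$ intervals $I=(a,a+h]$ with distinct dyadic lengths $h$ and with $h\mid a$. Put $v_I=v_{a+h}-v_a$. Then $v_t=\sum_Iv_I$, and $|v_I|\le h$ by Lemma 3. Storing all the $v_I$ costs $\tilde O(R^2)$.

For each pair $(i,I)$ that is used, keep a queue of independent samples of $\mathcal N((Mv_I)_i,\sigma_0^2)$, where $\sigma_0^2=\sigma^2/(L+1)$. To answer a request, remove one sample for each interval, sum them, and add noise to bring the variance to $\sigma^2$. No sample influences the run before it is removed, so the answers are fresh even for adaptive requests.

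Empty queues are refilled on demand with $s=1,2,4,\dots$ samples. For one refill, use Lemma 5 to obtain $V\sim\mathcal N((Mv_I)_i,\sigma_0^2/s)$ at cost $\tilde O(h\sqrt s)$. Draw independent $\zeta_1,\dots,\zeta_s\sim\mathcal N(0,\sigma_0^2)$ classically, with average $\bar\zeta$. The variables $V+\zeta_l-\bar\zeta$ are jointly Gaussian with covariance $\sigma_0^2$ times the identity, so they are the required samples.

A queue that serves $s_{i,I}$ requests therefore costs $\tilde O(h\sqrt{s_{i,I}}+s_{i,I})$. For each $h$ there are at most $NR/h$ queues, serving at most $Y$ requests in total. By Cauchy–Schwarz their cost is $\tilde O(\sqrt{hNRY}+Y)$. Summing over the lags $h\le R$ proves the claim. ∎

### Quantum methods for finding heavy indices

A noisy threshold test is unreliable near its threshold, so we use the following form of repeated search.

**Lemma 7.** Consider $J$ positions and a quantum test. It accepts *good* positions with probability at least $1/2$ and *bad* positions with negligible probability, with no promise on the others. With negligible error, one can report a set $F$ containing all good positions and no bad ones, using $\tilde O(\sqrt{J(1+|F|)})$ tests.

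*Proof.* On an interval $I$ of positions, apply amplitude amplification to the experiment that picks a uniform position and accepts if it is unreported and passes the test. With $\tilde O(\sqrt{|I|})$ tests, this succeeds whenever $I$ contains an unreported good position and never returns a bad one, up to negligible error. On failure, stop. On success, report the position and, if $|I|>1$, recurse on both halves of $I$.

Start from the whole list. An unreported good position keeps the recursion alive down to its own singleton, so it is eventually reported. Each success reports a new position, so there are at most $2|F|+1$ calls. Calls at the same depth use disjoint intervals, and by Cauchy–Schwarz they cost $\tilde O(\sqrt{J(2|F|+1)})$ tests together. There are $O(\log J)$ depths. ∎

### Quantum methods for Gibbs sampling

**Proposition 8.** A quantum algorithm produces batches whose joint law is negligibly far from that of iteration (1). Except with negligible probability, its cost is $\tilde O(R^2\sqrt{N\rho})$, where $\rho$ is the envelope of the realized run. The algorithm may query a uniformly random string.

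*Proof.* Round $0$ samples the uniform distribution. In round $t\ge1$ we hold a number $c_t$ such that the weights $w_i=\exp((Mv_t)_i-c_t)$ satisfy

$$W:=\sum_iw_i\in[1/64,1/4].\tag{4}$$

By Lemma 3, $c_1=\ln(16N)$ is a valid first choice.

A *reading* of $i$ is a variable $\hat w=w_ie^{\zeta-\sigma^2/2}$ with fresh $\zeta\sim\mathcal N(0,\sigma^2)$. It can be obtained from Lemma 5 or Lemma 6, and $\mathbb E\hat w=w_i$. Choose $1/\sigma=\tilde O(1)$ so that $\hat w\in[w_i/2,2w_i]$ except with negligible probability.

*An ideal sampler.* Let $\Lambda=C_0R$ for a large constant $C_0$, and let $\mu_\ell=\Lambda2^{-\ell}$. For each index $i$ and each level $\ell\in\mathbb Z$, create an independent Poisson number of *tickets* with mean $\mu_\ell$. Each ticket receives its own reading of $i$. If $2^{-\ell-1}<\hat w\le2^{-\ell}$, it is accepted with probability $2^\ell\hat w$; otherwise it is rejected.

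By Poisson thinning, the numbers of accepted tickets of the different indices are independent Poisson variables, with means

$$\sum_\ell\mu_\ell\,2^\ell\,\mathbb E\big[\hat w\,\mathbf 1\{2^{-\ell-1}<\hat w\le2^{-\ell}\}\big]=\Lambda w_i .$$

Given their total number $Z$, the accepted tickets in random order are therefore independent samples of $p_t$. Except with negligible probability, $\Lambda W/2\le Z\le2\Lambda W$, and in particular $Z\ge R$. We return the first $R$ samples and set $c_{t+1}=c_t+\ln(16Z/\Lambda)$. This shift rescales the current total weight into $[1/32,1/8]$. By Lemma 3, the next update changes it by a factor of less than $2$, so (4) persists.

Let $K$ be a sufficiently large multiple of $\log NR$. The expected number of accepted tickets outside the levels $0,\dots,K$ is at most $\Lambda\sum_i\mathbb E[\hat w\mathbf 1\{\hat w>1\}]+\Lambda N2^{-K}$. This is negligible, so we discard those levels.

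*Implementation.* At level $\ell$, call $i$ *heavy* if $w_i\ge2^{-\ell}/4$ and *light* if $w_i<2^{-\ell}/16$. Up to negligible error, only tickets of heavy indices are accepted. Likewise, the test $\hat w\ge2^{-\ell}/8$ passes heavy indices and rejects light ones. By Lemma 5, this test runs coherently at cost $\tilde O(R)$.

Each level keeps a set $S_\ell$, initially empty, from which nothing is ever removed. In the searches below, a position is good if its index is heavy and outside $S_\ell$. It is bad if its index is light or inside $S_\ell$. In each round we process level $\ell$ as follows.

- If $\mu_\ell\ge1$, apply Lemma 7 to the list $1,\dots,N$ and add the reported indices to $S_\ell$. Then draw $\mathrm{Poisson}(\mu_\ell|S_\ell|)$ tickets with independent uniform indices in $S_\ell$.
- If $\mu_\ell<1$, first draw $\mathrm{Poisson}(\mu_\ell|S_\ell|)$ tickets from $S_\ell$ in the same way. Next draw $J\sim\mathrm{Poisson}(N\mu_\ell)$, and regard an unused part of the random string as a list of $J$ independent uniform indices. Its entries outside $S_\ell$ are the tickets of the unstored indices. Apply Lemma 7 to this list, keep the reported tickets, and then add their indices to $S_\ell$.

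Every ticket drawn or kept receives a fresh reading from Lemma 6 and undergoes the acceptance rule.

In both cases the ticket counts have the independent Poisson laws of the ideal sampler. Every ticket of a heavy index is processed, and the omitted tickets would have been rejected. Thus, given any history satisfying (4), the two samplers agree up to negligible error. Induction over the rounds proves the claim about the joint law.

*Cost of the searches.* An index enters $S_\ell$ only in a round where it is not light. In that round $p_{t,i}=w_i/W\ge2^{-\ell}/4$. Hence, throughout the run,

$$|S_\ell|\le4\rho\,2^\ell.\tag{5}$$

Poisson tail bounds show that each index occurs $\tilde O(1)$ times in any list, and that each list has length $\tilde O(1+N\nu_\ell)$, where $\nu_\ell=\min(1,\mu_\ell)$. Let $F_t$ be the set reported at level $\ell$ in round $t$. An index is reported in at most one round, so (5) gives $\sum_t|F_t|=\tilde O(\rho2^\ell)$.

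If $N\nu_\ell<1$, the level uses $\tilde O(R)$ tests in total. Otherwise, by Lemma 7 and Cauchy–Schwarz, the number of tests is

$$\tilde O\Big(\sqrt{N\nu_\ell\,R\,(R+\rho2^\ell)}\Big)=\tilde O\big(R\sqrt{N\rho}\big),$$

where we used $\nu_\ell\le1$ and $\nu_\ell2^\ell\le\Lambda$. Each test costs $\tilde O(R)$, and there are $\tilde O(1)$ levels. Drawing $J$ costs $\tilde O(\sqrt N)$ per round, by tabulating its law near the mean.

*Cost of the readings.* By (5), the number of tickets drawn from $S_\ell$ in a round is Poisson with mean at most $4\Lambda\rho$. At most $4\cdot2^\ell$ indices are not light, so the number kept from the search is bounded by a Poisson variable with mean $4\Lambda$. The whole run therefore makes $Y=\tilde O(R^2\rho)$ requests. Lemma 6 answers them at cost $\tilde O(R^2\sqrt{N\rho}+R^2\rho)$, and $\rho\le N$ completes the proof. ∎

*Proof of Theorem 1.* By Proposition 4 and Markov's inequality, the exact iteration has $\operatorname{err}(\bar z)\le\delta$ with probability at least $0.95$. With probability at least $0.9$, its envelope is at most ten times the bound in that proposition. Run the algorithm of Proposition 8, and abort if it exceeds the corresponding budget $\tilde O(R^2\sqrt N)$. It succeeds with probability above $2/3$, and $\bar z$ has at most $R^2$ nonzero entries.

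It remains to remove the random string. A time-$q$ quantum algorithm that queries a uniformly random string can be simulated without it in time $\tilde O(q)$, using $\tilde O(q)$ bits of quantum-readable memory [20, Claim 1]. Since $R=O(\epsilon^{-1}\ln N)$, the theorem follows. ∎

## Lower bounds

In this section we prove Theorem 2. We hide about $\epsilon^{-2}$ slightly favorable rows in a random matrix and show that every equilibrium reveals many of them. That random games force large supports goes back at least to Klein and Young [21].

Replacing $A$ by $-A^{\mathsf T}$ if necessary, assume $m\ge n$. Put

$$r=\lfloor1/(4\epsilon)\rfloor,\qquad b=1/r\in[4\epsilon,1/2],\qquad k=\lceil64r^2\ln m\rceil .$$

Fix a set $S$ of $k$ *special* rows. Let the entries of $A$ be independent signs, with mean $b$ in special rows and mean $0$ in the other, *ordinary*, rows. For $x\in\Delta_m$ define $T(x)=\{i:x_i\ge1/(8k)\}$, so that $|T(x)|\le8k$.

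### Equilibria of the planted game

**Lemma 9.** If $C$ is large enough, then with probability at least $0.9$ every $\epsilon$-equilibrium $(x,y)$ satisfies $|T(x)\cap S|\ge r^2/4096$.

*Proof.* By Hoeffding's inequality, except with probability $2/m$, two events hold. Every column has average at least $3b/4$ over $S$, and every row average exceeds its expectation by at most $b/4$.

The first event shows that the value of the game is at least $3b/4$. Thus $\min_j(A^{\mathsf T}x)_j\ge3b/4-\epsilon\ge b/2$. Averaging over $j$ and using the second event gives $b/2\le b\sum_{i\in S}x_i+b/4$, so $\sum_{i\in S}x_i\ge1/4$.

We next show that $x$ is spread out. Let $a_1,\dots,a_n$ be the columns, let $a$ be an independent copy of a column, and let $\psi(s)=\max(-s,0)$. This function is $1$-Lipschitz and vanishes at zero. Symmetrization and the contraction principle [22], each costing a factor of $2$, give

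$$\mathbb E\sup_{x\in\Delta_m}\Big|\frac1n\sum_j\psi(\langle x,a_j\rangle)-\mathbb E_a\psi(\langle x,a\rangle)\Big|\le4\,\mathbb E\Big\|\frac1n\sum_j\chi_ja_j\Big\|_\infty\le4\sqrt{\frac{2\ln2m}n}\le\frac b{20},$$

where the $\chi_j$ are independent uniform signs. With probability at least $0.95$, the supremum is at most $b$. At an equilibrium all the $\langle x,a_j\rangle$ are positive, so $\mathbb E_a\psi(\langle x,a\rangle)\le b$.

Let $U=\langle x,a-\mathbb Ea\rangle$. Since $\langle x,\mathbb Ea\rangle\le b$, we have $\frac12\mathbb E|U|=\mathbb E\psi(U)\le2b$. A sign with mean $\mu\in[0,1/2]$ has variance at least $3/4$ and fourth cumulant $-2(1-\mu^2)(1-3\mu^2)\le0$. Hence $\mathbb EU^2\ge\frac34\|x\|_2^2$ and $\mathbb EU^4\le3(\mathbb EU^2)^2$. Hölder's inequality gives

$$\mathbb E|U|\ge(\mathbb EU^2)^{3/2}/(\mathbb EU^4)^{1/2}\ge\|x\|_2/2,$$

and so $\|x\|_2\le8b$.

The special rows outside $T(x)$ carry mass at most $1/8$, so those inside carry mass at least $1/8$. By Cauchy–Schwarz, $1/8\le8b\sqrt{|T(x)\cap S|}$. ∎

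Now take a solver with $Q$ queries, which we may assume always outputs probability vectors. Run it after a uniformly random permutation of the rows. With probability at least $1/2$, it succeeds and the conclusion of Lemma 9 holds. By symmetry, each special row then belongs to $T(x)$ with probability at least

$$\kappa:=r^2/(8192k)=\Theta(1/\ln m).$$

Each ordinary row belongs to $T(x)$ with probability at most $8k/(m-k)$. This is at most $\kappa/4$ for large $C$, because $m\ge C\epsilon^{-2}\ln^2m$.

### Query complexity of recovering the planted rows

*Proof of Theorem 2.* Consider tables $X\in\{\pm1\}^{m\times2r}$ in which $k$ special rows have $r+1$ positive entries and all other rows have $r$. We first bound the quantum cost of identifying the special rows.

We use the spectral adversary bound [23, 24]. If $\Gamma$ is the adjacency matrix of a graph whose edges join inputs with different answers, then $\Omega(\|\Gamma\|/\max_e\|\Gamma_e\|)$ queries are necessary. Here $\Gamma_e$ retains the edges whose endpoints differ at position $e$.

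Join two tables if one arises from the other by flipping a positive entry of a special row and a negative entry of an ordinary row. This graph is regular of degree $d_0=k(r+1)(m-k)r$, so $\|\Gamma\|=d_0$. Each $\Gamma_e$ is bipartite, with degrees at most $(m-k)r$ on one side and $k(r+1)$ on the other. Thus $\|\Gamma_e\|\le\sqrt{d_0}$, and identifying $S$ takes $\Omega(\sqrt{d_0})=\Omega(r\sqrt{km})$ queries.

Given $X$, choose independent uniform positions $l_{ij}\in\{1,\dots,2r\}$ and set $A_{ij}=X_{i,l_{ij}}$. This matrix has exactly the planted distribution, and one query to it costs one query to $X$. Run the solver $O(\kappa^{-1}\ln m)=O(\ln^2m)$ times with fresh positions and permutations. Keep the rows that lie in $T(x)$ in at least a fraction $\kappa/2$ of the runs. By the Chernoff and union bounds, this recovers $S$ with probability at least $2/3$. Therefore

$$Q\ln^2m=\Omega(r\sqrt{km})=\Omega\big(\epsilon^{-2}\sqrt{m\ln m}\big),$$

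which is the quantum claim.

For the classical claim, choose $k-1$ special rows and one further row $i$ uniformly at random. Let $P_1$ and $P_0$ be the joint laws of these choices and the solver's transcript when $i$ is special and ordinary, respectively. We have shown that $P_1[i\in T(x)]\ge\kappa$.

Under $P_0$, given the special rows, $i$ is independent of the transcript. Hence $P_0[i\in T(x)]\le\kappa/4$, and row $i$ receives at most $Q/(m-k)$ queries in expectation. Each such query contributes at most $-\frac12\ln(1-b^2)\le b^2$ to the relative entropy. The chain rule, data processing and the Hellinger bound give

$$\frac{b^2Q}{m-k}\ge\mathrm{KL}(P_0\|P_1)\ge\big(\sqrt\kappa-\sqrt{\kappa/4}\big)^2=\frac\kappa4 .$$

Thus $Q=\Omega(m\epsilon^{-2}/\ln m)$. ∎

## Pricing and hedging

Consider a one-period market with $m$ assets and $n$ scenarios, as in ref. [2]. Let $G_{ij}\in[-1,1]$ be the discounted net gain of asset $i$ in scenario $j$, and let $f_j\in[0,1]$ be the discounted payoff of a derivative. Both are given by oracles. Under a gross position limit $H\ge1$, the superhedging price is

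$$\Pi=\min_{\|\phi\|_1\le H}\max_j\big(f_j-(G^{\mathsf T}\phi)_j\big)=\max_{y\in\Delta_n}\big(f^{\mathsf T}y-H\|Gy\|_\infty\big).$$

The second expression optimizes over pricing measures, with a penalty for violating the martingale condition $Gy=0$.

**Corollary 10.** In time $\tilde O(\sqrt{m+n}\,H^2/\epsilon^2)$, a bounded-error quantum algorithm outputs $\Pi$ to within $\epsilon$, together with an $\epsilon$-optimal hedge $\phi$ and an $\epsilon$-optimal measure $y$.

*Proof.* Form the game with $2m$ rows and entries $A_{(\pm,i),j}=(\pm HG_{ij}-f_j)/(H+1)$. As $x$ ranges over $\Delta_{2m}$, the vector $\phi=H(x_+-x_-)$ ranges over all admissible portfolios. The value of the game is therefore $-\Pi/(H+1)$. Apply Theorem 1 with error $\epsilon/(2H+2)$, and estimate $x^{\mathsf T}Ay$ to the same error from $O(H^2/\epsilon^2)$ classical samples. ∎

Taking $f=0$ and $H=1$ gives arbitrage detection. If some unit portfolio gains more than $\epsilon$ in every scenario, the returned portfolio is an arbitrage. If a martingale measure exists, the returned measure prices every asset to within $\epsilon$.

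## Outlook

For large zero-sum games, the classical and quantum query complexities are $\tilde\Theta((m+n)/\epsilon^2)$ and $\tilde\Theta(\sqrt{m+n}/\epsilon^2)$. This class of convex programs thus has a provable quantum advantage that includes the cost of classical readout and needs no assumption on conditioning, rank or sparsity.

Several questions remain. Theorem 2 concerns finding strategies, so estimating only the value of a game, or only a price, may be cheaper. The optimal complexity is also open when $\min(m,n)$ is well below $\epsilon^{-2}$. Our envelope argument is coordinatewise, and we have not extended it to the matrix multiplicative weights method used for semidefinite programs.

Finally, the bounds are asymptotic. We have not optimized the logarithmic factors, and our time bound allows a quantum-readable memory as large as the running time. The hardware obstacles discussed in ref. [1] therefore still stand between this speedup and a wall-clock advantage.

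## References

1. Herman, D. et al. Quantum computing for finance. arXiv:2307.11230 (2023).
2. Rebentrost, P., Luongo, A., Bosch, S. & Lloyd, S. Quantum computational finance: martingale asset pricing for incomplete markets. arXiv:2209.08867 (2022).
3. van Apeldoorn, J. & Gilyén, A. Quantum algorithms for zero-sum games. arXiv:1904.03180 (2019).
4. Bouland, A., Getachew, Y., Jin, Y., Sidford, A. & Tian, K. Quantum speedups for zero-sum games via improved dynamic Gibbs sampling. *ICML* (2023).
5. Grigoriadis, M. D. & Khachiyan, L. G. A sublinear-time randomized approximation algorithm for matrix games. *Oper. Res. Lett.* **18**, 53 (1995).
6. Li, T., Chakrabarti, S. & Wu, X. Sublinear quantum algorithms for training linear and kernel-based classifiers. *ICML* (2019).
7. Sannia, A., Jasser, B., Lloyd, S. & Menta, R. Approximate Nash equilibria in zero-sum games via Heisenberg-scaling quantum estimation. arXiv:2612.39580 (2026).
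8. Senge, S. LAIF: Autoresearch for the rest of us, Section 10.31.2. arXiv:2612.01141 (2026).
9. Clarkson, K. L., Hazan, E. & Woodruff, D. P. Sublinear optimization for machine learning. *J. ACM* **59** (2012).
10. Gao, M., Ji, Z., Li, T. & Wang, Q. Logarithmic-regret quantum learning algorithms for zero-sum games. *NeurIPS* (2023).
11. Rakhlin, A. & Sridharan, K. Optimization, learning, and games with predictable sequences. *NeurIPS* (2013).
12. Anagnostides, I., Panageas, I., Farina, G. & Sandholm, T. On last-iterate convergence beyond zero-sum games. *ICML* (2022).
13. Karmarkar, I., O'Carroll, L. & Sidford, A. Solving matrix games with near-optimal matvec complexity. arXiv:2601.02347 (2026).
14. Hamoudi, Y. Preparing many copies of a quantum state in the black-box model. *Phys. Rev. A* **105**, 062440 (2022).
15. Brassard, G., Høyer, P., Mosca, M. & Tapp, A. Quantum amplitude amplification and estimation. *Contemp. Math.* **305**, 53 (2002).
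16. Gale, D., Kuhn, H. W. & Tucker, A. W. On symmetric games. In *Contributions to the Theory of Games I* (1950).
17. Chen, Y., Gilyén, A. & de Wolf, R. A quantum speed-up for approximating the top eigenvectors of a matrix. *SODA* (2025).
18. Gilyén, A., Arunachalam, S. & Wiebe, N. Optimizing quantum optimization algorithms via faster quantum gradient computation. *SODA* (2019).
19. Dür, W., Sekatski, P. & Skotiniotis, M. Deterministic superreplication of one-parameter unitary transformations. *Phys. Rev. Lett.* **114**, 120503 (2015).
20. Apers, S. & de Wolf, R. Quantum speedup for graph sparsification, cut approximation and Laplacian solving. arXiv:1911.07306 (2019).
21. Klein, P. & Young, N. E. On the number of iterations for Dantzig–Wolfe optimization and packing-covering approximation algorithms. *SIAM J. Comput.* **44** (2015).
22. Ledoux, M. & Talagrand, M. *Probability in Banach Spaces*, Lemma 6.3 and Theorem 4.12 (Springer, 1991).
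23. Ambainis, A. Quantum lower bounds by quantum arguments. *J. Comput. Syst. Sci.* **64**, 750 (2002).
24. Barnum, H., Saks, M. & Szegedy, M. Quantum query complexity and semi-definite programming. *CCC* (2003).
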